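\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ASL}{ASL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Poly}{Poly}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}

\title{Stiffness and equidistribution for random subsets of $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the translation-invariant random subsets of $\Z^d$, $d\geq 2$, whose law is stationary under a random walk on $\SL_d(\Z)$. We treat every finitely supported walk that generates a strongly irreducible proximal group, thin groups included. We also treat every walk that generates $\SL_d(\Z)$ as a semigroup, with no moment condition.

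Stationarity forces invariance, and each ergodic law is obtained exactly by drawing a random polynomial map to a product of nilmanifolds and then sampling the sites independently. For the first class of walks, we prove that an arbitrary translation-invariant law equidistributes towards a mixture of such processes. This strengthens the classification of $\ASL_d(\Z)$-invariant random subsets by Fr\k{a}czyk and Machado. An example shows that the tori in their statement have to be replaced by nilmanifolds.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Stationary random subsets}
Fr\k{a}czyk and Machado \cite{FM} studied the random subsets of $\Z^d$ whose law is invariant under $\ASL_d(\Z)=\SL_d(\Z)\ltimes\Z^d$. According to their main theorem, for $d\geq3$ such a set agrees, outside a set of small intensity, with one built from a random polynomial by independent sampling. We show that this rigidity survives when invariance under the linear part is only assumed \emph{on average}.

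Let $d\geq2$, let $\mu$ be a probability measure on $\SL_d(\Z)$, and let $\Gamma$ be the group generated by its support. A random set $\Lambda\subset\Z^d$ is \emph{$\mu$-stationary} if $g^{-1}\Lambda$ has the law of $\Lambda$ when $g\sim\mu$ is independent of $\Lambda$. This is a single linear equation on the law of $\Lambda$. Unlike the invariance equations, it can be solved by averaging any initial law. We work under either of two hypotheses.
\begin{enumerate}
\item[(A)] The measure $\mu$ is finitely supported, and $\Gamma$ is strongly irreducible and proximal on $\R^d$.
\item[(B)] The support of $\mu$ generates $\Gamma$ as a semigroup, and $\Gamma$ is Zariski dense in $\SL_d$ and contains a transvection.
\end{enumerate}
Strong irreducibility means that no finite union of non-zero proper subspaces is invariant. Proximality means that some element has a simple dominant eigenvalue. Hypothesis (A) allows any finitely generated Zariski dense subgroup, even a free group without unipotent elements, as well as Zariski dense subgroups of symplectic groups. Hypothesis (B) allows every non-degenerate measure on $\SL_d(\Z)$, however heavy its tails.

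We now describe the examples. Let $M=G/\Delta$ be a nilmanifold, with $G$ connected and simply connected, and let $\mathfrak g=\mathfrak g_0=\mathfrak g_1\supset\mathfrak g_2\supset\cdots$ be the lower central series of its Lie algebra. Write $\Poly_s(M)$ for the space of maps
$$\Z^d\to M,\qquad t\mapsto\exp\Big(\sum_{\mathbf j\in\Z_{\geq0}^d}t^{\mathbf j}X_{\mathbf j}\Big)\Delta,\qquad X_{\mathbf j}\in\mathfrak g_{\lceil|\mathbf j|/s\rceil}.$$
For a torus, these are the polynomials of degree at most $s$. The space $\Poly_s(M)$ is itself a nilmanifold, on which $\ASL_d(\Z)$ acts by precomposition. We call a measure on a nilmanifold \emph{algebraic} if it is the average of the Haar measures of finitely many connected subnilmanifolds.

\begin{defn}
Let $P_i\colon\Z^d\to M_i$, $i\geq1$, be random polynomial maps to nilmanifolds such that the law of each $(P_1,\dots,P_n)$ is algebraic and $\Gamma\ltimes\Z^d$-invariant. Let $\phi\colon\prod_iM_i\to[0,1]$ be Borel. The associated \emph{polynomial process} is obtained by drawing $P=(P_i)_i$ and then retaining each $t\in\Z^d$ independently with probability $\phi(P(t))$. It is \emph{finite-dimensional} if $\phi$ depends on finitely many coordinates.
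\end{defn}

Polynomial processes are $\Gamma\ltimes\Z^d$-invariant. Our main theorem says that there are no other stationary examples.

\begin{thm}\label{main}
Assume \textup{(A)} or \textup{(B)}, and let $\Lambda$ be a translation-invariant, $\mu$-stationary random subset of $\Z^d$.
\begin{enumerate}
\item The law of $\Lambda$ is $\Gamma\ltimes\Z^d$-invariant.
\item If this law is ergodic under $\Gamma\ltimes\Z^d$, then $\Lambda$ is a polynomial process. In particular, for each $\eps>0$ it has an invariant coupling with a finite-dimensional polynomial process $\Lambda'$ such that $\Prob(0\in\Lambda\triangle\Lambda')\leq\eps$.
\end{enumerate}
\end{thm}

The setting of \cite{FM} is the case where $\Gamma=\SL_d(\Z)$, $d\geq3$, and the law is invariant to begin with. Translation invariance cannot be omitted: a half-space whose normal follows a stationary measure on the sphere is stationary but not invariant.

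The polynomials in \cite[Theorem 1.2]{FM} take values in tori. That statement needs a correction, because of the following example.

\begin{prop}\label{heis}
There is an $\ASL_d(\Z)$-invariant polynomial process $\Lambda$, built on the Heisenberg nilmanifold, with the following property. If $\Lambda'$ is sampled in the same way from a translation-invariant random polynomial with values in a torus, then $\Prob(0\in\Lambda\triangle\Lambda')=1/2$ in every translation-invariant coupling.
\end{prop}

The step of \cite{FM} that fails for this example is the reduction to an abelian identity component in \cite[\S5]{FM}. Our proofs do not depend on that paper.

\subsection{Equidistribution}
Under (A) we can also start the walk from a law with no linear symmetry at all. Put $\rho_N=\frac1N\sum_{n=1}^N\mu^{*n}$, and let $Z^\infty$ be the join of the Host--Kra factors of the translation action.

\begin{thm}\label{equi}
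Assume \textup{(A)}, and let $\Lambda$ be any translation-invariant random subset of $\Z^d$. If $\gamma\sim\rho_N$ is independent of $\Lambda$, then $\gamma^{-1}\Lambda$ converges in law, as $N\to\infty$, to a mixture of polynomial processes. The limit depends only on the law of the field $\big(\Prob(t\in\Lambda\mid Z^\infty)\big)_{t\in\Z^d}$. If $\Lambda$ is weakly mixing, the limit is the Bernoulli set of the same intensity.
\end{thm}

\subsection{Earlier work and open cases}
Furstenberg \cite{Fu} called an action \emph{stiff} if its stationary measures are invariant. On the torus, stiffness under (A) is due to Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM}. Benoist and Quint \cite{BQ} classified stationary measures and proved equidistribution on homogeneous spaces. We use both results. Frisch and Vigdorovich \cite{FV} recently removed all moment conditions for $\SL_d(\Z)$ acting on the torus, and they also treat nilmanifolds. Case (B) of Lemma \ref{nilstiff} is a result of their kind, which we prove in the form we need.

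These theorems concern algebraic phase spaces. On $\{0,1\}^{\Z^d}$, the torus theorem controls the two-point correlations. Bj\"orklund and Bulinski \cite{BB} used it in this way, and obtained multiple recurrence in which each point is moved by its own matrix. Here all points are moved by the same matrix, and the correlations of higher order are the main difficulty.

Three questions remain open. We do not know how to remove proximality from (A), how to treat arbitrary $\mu$ when $\Gamma$ has no transvection, or whether the Ces\`aro average in Theorem \ref{equi} is needed for aperiodic walks.

\subsection{Outline of the proof}
As in \cite{FM}, we first show that $Z^\infty$ determines all correlations (\S\ref{s:HK}). Under (B), a martingale argument of Furstenberg gives enough invariance to apply the two ideas of \cite[\S3]{FM}, averaging along a transvection and Tao--Ziegler concatenation.

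Under (A) there may be no unipotent element to average along. If some correlation is not explained by $Z^\infty$, we nearly maximise it. This produces a field whose value at each site can be recomputed from other sites, in a way that is available at every scale. In \S\ref{s:comp} we show that such a field can be described on a box of side $L$ with only $L^\eta$ bits, for any $\eta>0$. The method is to extrapolate from small boxes to large ones while correcting errors. It is modelled on Bergman's use of extreme points for invariant ideals \cite{Be}, on the sampling of locally decodable codes \cite{KT}, and on Maurey's empirical method \cite{Pi}.

The bound passes to progressions whose step is a sum of boundedly many vectors produced by the walk. By \cite{BFLM} such sums behave like generic steps. Along a generic step, only functions on $Z^\infty$ can have so little complexity, and this is a contradiction.

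In \S\ref{s:poly} we regard the orbits in a nilsystem as points of $\Poly_1(M)$ and finish with homogeneous dynamics.

\section{Notation, conventions and preliminaries}

We use the Euclidean norm on $\R^d$ and the maximum norm on $\R^k$. We write $B(R)$ for the set of $t\in\Z^d$ with $|t|\leq R$, and $Q_R=\{0,\dots,R-1\}^d$. For $\Sigma\subset\Z^d$, the $n$-fold sumset is $n\Sigma$. Functions are real valued unless stated otherwise, and $T^tf=f\circ T^t$.

\subsection{Host--Kra factors}
Let a finitely generated abelian group act on $(X,\nu)$, preserving $\nu$ but not necessarily ergodically. For a tuple of subgroups $\mathbf H=(H_1,\dots,H_n)$, the box seminorm $\|f\|_{\mathbf H}$ is defined by taking the limit of
\begin{equation}\label{box}
\E_{h_j^0,h_j^1\in F_j}\int\prod_{\epsilon\in\{0,1\}^n}T^{h_1^{\epsilon_1}+\dots+h_n^{\epsilon_n}}f\,d\nu
\end{equation}
along F\o lner sets $F_j\subset H_j$ and extracting a $2^n$-th root. We use the following facts from \cite{TZ,Ho}.
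\begin{enumerate}
\item[(H1)] The quantity \eqref{box} does not increase when a finite multiset is added to $F_j$, and $\|f\|_{\mathbf H}^{2^n}$ is its infimum. Replacing the $H_j$ by subgroups does not decrease the seminorm.
\item[(H2)] There is a factor $Z_{\mathbf H}$, with conditional expectation $\pi_{\mathbf H}$, such that $\|f\|_{\mathbf H}=0$ if and only if $\pi_{\mathbf H}f=0$. If $f$ comes from a factor, then $\pi_{\mathbf H}f$ can be computed in that factor.
\item[(H3)] \cite[Theorem 1.16]{TZ} The meet $Z_{\mathbf H}\wedge Z_{\mathbf H'}$ is contained in the factor associated with the tuple $(H_i+H'_j)_{i,j}$.
\item[(H4)] If $|f_j|\leq1$, then $\big|\lim_N\frac1N\sum_{l\leq N}\int f_0\prod_{j=1}^nT^{lh_j}f_j\,d\nu\big|\leq\|f_0\|_{(\Z h_1,\dots,\Z h_n)}$.
\end{enumerate}

\begin{lem}\label{bessel}
Let $|f|\leq1$, and suppose that $\|f\|_{\mathbf H_i}^{2^n}\geq\eps$ for $N$ tuples $\mathbf H_i=(H_{i,1},\dots,H_{i,n})$. There is a set $I$ of at least $\eps^2N$ indices such that $\|f\|_{\mathbf H}>0$, where $\mathbf H$ lists the groups $\sum_{i\in I}H_{i,j(i)}$ for all maps $j\colon I\to\{1,\dots,n\}$.
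\end{lem}

\begin{proof}
Put $\pi_i=\pi_{\mathbf H_i}$. We have $\|\pi_if\|_2\geq\|\pi_if\|_{\mathbf H_i}^{2^n}=\|f\|_{\mathbf H_i}^{2^n}\geq\eps$. By (H2), each $\pi_i$ preserves the range of every other, so these projections commute. With $\pi_I=\prod_{i\in I}\pi_i\prod_{i\notin I}(1-\pi_i)$ we get $\sum_I|I|\,\|\pi_If\|_2^2\geq\eps^2N$. Thus $\pi_If\neq0$ for some $I$ with $|I|\geq\eps^2N$. Now apply (H3).
\end{proof}

For a $\Z^d$-action, $Z^\infty$ is the join of the factors $Z_{(\Z^d,\dots,\Z^d)}$, and $\pi$ denotes the conditional expectation onto it. We say that a bounded function on $\Z^d$ is \emph{null} if the averages of its absolute value over cubes tend to zero as the side grows, uniformly in the position of the cube. The following facts are standard \cite{HK,Zi,Gr,FK,JM}.
\begin{enumerate}
\item[(H5)] The factor $Z^\infty$ does not change if $\Z^d$ is replaced by a subgroup of finite index. The projection $\pi$ can be computed separately in the ergodic components.
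\item[(H6)] If $f$ is bounded, $\pi f=0$ and $S\subset\Z$ is finite and non-empty, then $h\mapsto\int\prod_{j\in S}T^{jh}f\,d\nu$ is null.
\item[(H7)] In an ergodic system, $Z^\infty$ is generated by countably many nilsystem factors. Every factor whose ergodic components are nilsystems is contained in $Z^\infty$.
\end{enumerate}

\subsection{Nilmanifolds}
Every ergodic $\Z^d$-nilsystem embeds in a nilmanifold $M=G/\Delta$, with $G$ connected and simply connected, so that its orbits belong to $\Poly_1(M)$ \cite{Le}. Translation by $t$ has Lipschitz constant polynomial in $|t|$, since the adjoint action is unipotent. Hence the restrictions to $Q_R$ of the orbits, observed through a Lipschitz function, can be approximated uniformly to any fixed accuracy by $R^{O(1)}$ functions.

We use two theorems of Leibman \cite{Le}. A polynomial map $\Z^n\to M$ is, on each coset of a suitable finite-index subgroup, equidistributed in a connected subnilmanifold along every F\o lner sequence. Also, a polynomial sequence in $M$ is equidistributed unless some non-trivial character of the torus $G/[G,G]\Delta$ is constant along it.

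\begin{thm}[Benoist--Quint \cite{BQ}]\label{BQthm}
Consider a finitely supported random walk by automorphisms of a nilmanifold. Suppose that the Zariski closure of the group it generates, acting on the Lie algebra, is semisimple with no compact factor. Then, from every starting point, the Ces\`aro averages of the laws of the walk converge to an invariant algebraic measure.
\end{thm}

Under (A), this applies to $\Gamma$ acting on $\Poly_s(M)$. Indeed, the identity component of the Zariski closure of $\Gamma$ is irreducible, hence reductive. It is proximal, so its centre acts by real scalars and is finite. A compact connected normal subgroup fixes the attracting line of a proximal element, and therefore acts trivially.

\subsection{Stationary systems}
A \emph{stationary system} is a compact metric space $X$ with a continuous action $T$ of $\Z^d$, a continuous right action of $\Gamma$ satisfying $T^t(x\gamma)=(T^{\gamma t}x)\gamma$, and a $T$-invariant probability measure $\nu$ such that $\sum_g\mu(g)\,\nu g=\nu$. The basic example is a space of fields on $\Z^d$, with $x\gamma=x\circ\gamma$. We write $\nu*\rho=\sum_\gamma\rho(\gamma)\,\nu\gamma$ and $\gamma_n=g_1\cdots g_n$, where the $g_i$ are independent with law $\mu$. Below, $\gamma$ lies in the semigroup generated by the support of $\mu$, so that $\nu\gamma\ll\nu$.

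Let $\mathcal I$ be the $\sigma$-algebra of sets invariant, modulo $\nu$, under the support of $\mu$. For $f\in L^\infty(\mathcal I)$ we have
\begin{equation}\label{transport}
(T^uf)(x\gamma)=(T^{\gamma u}f)(x).
\end{equation}
For bounded $\Phi$, the ergodic theorem for Markov operators gives
\begin{equation}\label{hopf}
\sum_\gamma\rho_N(\gamma)\Phi(x\gamma)\longrightarrow\E(\Phi\mid\mathcal I)(x)\quad\text{almost everywhere.}
\end{equation}

A \emph{component} $\omega$ is an ergodic component of $\nu$ under translations. If $\omega$ is the component of $x$, then $\omega\gamma$ is that of $x\gamma$. The map $x\mapsto x\gamma$ is an isomorphism between them, up to an automorphism of $\Z^d$. Automorphisms of $\Z^d$ do not affect $Z^\infty$, so (H5) shows that $\pi$ preserves $L^\infty(\mathcal I)$.

\begin{lem}\label{mart}
Assume \textup{(B)}. If $\nu$ is a stationary measure on a $\Gamma$-space and $\Phi$ is bounded, then $\E\int\Phi(xg\gamma_n)\,d\nu\to\int\Phi\,d\nu$ for every $g\in\Gamma$.
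\end{lem}

\begin{proof}
Put $c(\gamma)=\int\Phi(x\gamma)\,d\nu$. Then $c(g_n\cdots g_1)$ is a bounded martingale with mean $c(1)$, so its increments over $j$ steps tend to zero in $L^2$. Choose $j$ with $\mu^{*j}(g)>0$.
\end{proof}

\subsection{Random matrix products}
Under either hypothesis, a stationary measure on projective space, for $\mu$ or its transpose, gives no mass to proper subspaces. For the rest of this section assume (A). We use the following classical facts \cite{BL,BQbook}.
\begin{enumerate}
\item[(R1)] Almost surely $\frac1n\log\|\gamma_n\|\to\lambda_1>0$. For $\lambda>\lambda_1$, the probability that $\|\gamma_n\|>e^{\lambda n}$ decays exponentially.
\item[(R2)] For non-zero $\theta,u\in\R^d$, we have $|\langle\theta,\gamma_nu\rangle|\to\infty$ in probability.
\item[(R3)] Almost surely there are unit vectors $\xi$ and $\zeta_n$ with $\gamma_n/\|\gamma_n\|-\xi\zeta_n^{\mathsf T}\to0$. The line $\R\xi$ lies in any given hyperplane with probability zero.
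\end{enumerate}
For $u\in\Z^d\setminus\{0\}$, let $\sigma_{n,u}$ be the law of $\gamma_nu$, and put $\hat\sigma_{n,u}(\alpha)=\E e^{2\pi i\langle\alpha,\gamma_nu\rangle}$ for $\alpha\in\T^d$.

\begin{thm}[{\cite[Theorem A]{BFLM}}]\label{BFLMthm}
For $0<\lambda<\lambda_1$ there is $C=C(\mu,u,\lambda)$ with the following property. If $0<\eps<1$, $n\geq C\log(2/\eps)$ and $|\hat\sigma_{n,u}(\alpha)|>\eps$, then $\alpha$ is within $e^{-\lambda n}$ of a rational point with denominator at most $(2/\eps)^C$.
\end{thm}

In particular $\hat\sigma_{n,u}(\alpha)\to0$ for irrational $\alpha$. Distinct rational points with denominators at most $q$ are $q^{-2}$-separated. So if $\alpha$ has exact denominator $q$, then
\begin{equation}\label{ratl}
|\hat\sigma_{n,u}(\alpha)|\leq4q^{-1/C}\qquad\text{for }n\geq(1+2/\lambda)\log q.
\end{equation}
The set where $|\hat\sigma_{n,u}|>\eps$ has measure $O(\eps^{-C(d+1)}e^{-\lambda dn})$ when $\eps\geq2e^{-n/C}$. Integrating over $\eps$ gives, for all large $r$,
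\begin{equation}\label{flat}
\int_{\T^d}|\hat\sigma_{n,u}|^r=O(e^{-\lambda dn}).
\end{equation}
From now on $v_*=(1,0,\dots,0)$ and $\sigma_n=\sigma_{n,v_*}$.

\begin{lem}\label{generic}
For $0<\vartheta<1$ there is $r$ with the following property. If $b$ is null, then its integral against $\tau=\sigma_m^{*r}*\sigma_n^{*r}$ tends to zero as $m\to\infty$, uniformly for $(1+\vartheta)m\leq n\leq m/\vartheta$.
\end{lem}

\begin{proof}
Choose $\lambda<\lambda_1<(1+\vartheta)\lambda$, and put $H=e^{\lambda n}$. Let $\psi_0$ be a Schwartz function on $\R^d$ whose Fourier transform takes values in $[0,1]$, equals $1$ on the unit ball, and vanishes outside the ball of radius $2$. For $t\in\Z^d$ put $\psi(t)=H^{-d}\psi_0(t/H)$ and $\psi_\alpha(t)=e^{-2\pi i\langle\alpha,t\rangle}\psi(t)$. By (R1) there is $c>0$, independent of $r$, such that
$$\big\|\sigma_m^{*r}*\psi_\alpha-\hat\sigma_m(\alpha)^r\psi_\alpha\big\|_{\ell^1}=O(re^{-cm})\quad\text{uniformly in }\alpha.$$
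Let $\mathcal Q$ be the set of rational points with denominator at most $e^{c'm}$. Take $c'$ so small that $(d+1)c'<c$, that \eqref{ratl} applies at time $m$ on $\mathcal Q$, and that the $\hat\psi_\alpha$, $\alpha\in\mathcal Q$, have disjoint supports.

By Theorem \ref{BFLMthm}, the function $\tau-\sum_{\alpha\in\mathcal Q}\tau*\psi_\alpha$ is bounded pointwise by $(2e^{-c'm/C})^r$. The support of $\tau$ has $O(r^de^{C'm})$ points, with $C'$ independent of $r$. So for large $r$ this error has total mass $o(1)$ on the support. For large $r$, \eqref{ratl} also gives $\sum_{\mathcal Q}|\hat\sigma_m(\alpha)|^r=O(1)$. Hence $\tau\leq O(1)\,\sigma_n^{*r}*|\psi|$, up to an error of mass $o(1)$. Since $b$ is null, the sum of $|b|$ against any translate of $|\psi|$ tends to zero uniformly.
\end{proof}

\section{Reduction to Host--Kra factors}\label{s:HK}

\begin{thm}\label{reduction}
Assume \textup{(A)} or \textup{(B)}. Let $(X,\nu)$ be a stationary system, let $v_1,\dots,v_k\in\Z^d$ be distinct, and let $f_1,\dots,f_k\in L^\infty(\mathcal I)$. Then
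$$\int\prod_{i=1}^kT^{v_i}f_i\,d\nu=\int\prod_{i=1}^kT^{v_i}\pi f_i\,d\nu.$$
\end{thm}

We may assume that $k\geq2$ and $|f_i|\leq1$. We write $f=(f_1,\dots,f_k)$.

\subsection{Groups containing a transvection}

\begin{proof}[Proof of Theorem \ref{reduction} under \textup{(B)}]
Since $\pi$ preserves $L^\infty(\mathcal I)$, it suffices to show that $c:=\int\prod_iT^{v_i}f_i\,d\nu\neq0$ implies $\pi f_1\neq0$.

\emph{Step 1 (a limit system).} Let $\mathcal G=\Mat_d(\Z)\otimes\Z^d$, and let $\iota_n\colon\mathcal G\to\Z^d$ be the random homomorphism $B\otimes v\mapsto B\gamma_nv$. Take a limit point of the laws of the fields $(f(T^{\iota_n(t)}x))_{t\in\mathcal G}$. It is a $\mathcal G$-invariant measure. Let $y_1,\dots,y_k$ be the coordinates at the origin. By stationarity, the restriction of the field to $1\otimes\Z^d$ has the law of $(T^tf)_{t}$. By Lemma \ref{mart},
$$\int\prod_iT^{g\otimes v_i}y_i=c\qquad\text{for all }g\in\Gamma.$$
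Take $g=(1+lN)g_0$, where $1+N\in\Gamma$ is a transvection and $g_0\in\Gamma$, and average over $l$. By (H4), the seminorm of $y_1$ along $\big(\Z\,B\otimes(v_j-v_1)\big)_{j\geq2}$ is at least $|c|$, where $B=Ng_0$.

These matrices $B$ are Zariski dense in the variety of matrices of rank at most one, which is irreducible and spans $\Mat_d$. So we can choose arbitrarily many of them such that any $d^2$ are linearly independent. Apply Lemma \ref{bessel}, with so many that $|I|\geq kd^2$. By the pigeonhole principle, each group in the resulting tuple contains a non-zero multiple of some $1\otimes(v_j-v_1)$. By (H1), there are non-zero $u_1,\dots,u_n\in\Z^d$ with
$$\eps:=\|f_1\|^{2^n}_{(\Z u_1,\dots,\Z u_n)}>0.$$

\emph{Step 2 (concatenation).} By stationarity and \eqref{transport}, $\eps$ is the $\rho_N$-average of $\|f_1\|^{2^n}_{(\Z\gamma u_j)_j}$. So the set of $\gamma$ for which this quantity is at least $\eps/2$ has $\rho_N$-measure at least $\eps/2$, for every $N$. For a proper subspace $W$ we have $\rho_N\{\gamma:\gamma u_j\in W\}\to0$, because stationary measures on projective space do not charge $W$. We can therefore choose arbitrarily many $\gamma$ in that set such that, for each $j$, any $d$ of the vectors $\gamma u_j$ are linearly independent. Lemma \ref{bessel} now gives a tuple of finite-index subgroups along which the seminorm of $f_1$ is positive. By (H1) and (H5), $\pi f_1\neq0$.
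\end{proof}

\subsection{An approximate fixed point}\label{s:fix}
Assume (A) until the end of \S\ref{s:comp}. We first add a direction to the system. Let $\Gamma$ act on the unit sphere by $\theta\gamma=\gamma^{\mathsf T}\theta/|\gamma^{\mathsf T}\theta|$, and let translations act trivially on it. By compactness, $\nu$ lifts to a translation-invariant stationary measure on $X\times S^{d-1}$. By (H2) we may replace $X$ by this extension.

Almost surely the numbers $\langle\theta,v_i\rangle$ are distinct. Let $w$ be the indicator of the translation-invariant event $\langle\theta,v_1\rangle<\dots<\langle\theta,v_k\rangle$. Summing over the orderings of the $v_i$, we see that it suffices to prove that the multilinear form
$$\mathcal L(f)=\int w\prod_iT^{v_i}f_i\,d\nu-\int w\prod_iT^{v_i}\pi f_i\,d\nu$$
vanishes on $L^\infty(\mathcal I)^k$. For $|f|\leq1$ put
$$\Phi_i=w\prod_{j\neq i}T^{v_j-v_i}f_j,\qquad D_i=\E(\Phi_i\mid\mathcal I),\qquad s_i=\pi\,\E\Big(w\prod_{j\neq i}T^{v_j-v_i}\pi f_j\Bigm|\mathcal I\Big).$$
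Then $\mathcal L(f)=\int f_i(D_i-s_i)\,d\nu$, and neither $D_i$ nor $s_i$ involves $f_i$. The function $s=(s_i)_i$ is bounded by $1$, and is measurable with respect to both $\mathcal I$ and $Z^\infty$. For $\kappa\geq1$ define the \emph{defect}
$$\mathsf e=\max_i\big|f_i-\tanh\big(\kappa(D_i-s_i)\big)\big|\in L^\infty(\mathcal I).$$

\begin{lem}\label{variational}
If $\mathcal L\neq0$, there is $\kappa\geq1$ for which one can find $|f|\leq1$ with $\mathcal L(f)\geq1/\kappa$ and $\|\mathsf e\|_2$ arbitrarily small.
\end{lem}

\begin{proof}
Let $\beta(y)=\int_0^y\operatorname{artanh}$, so that $0\leq\beta\leq1$ and $\beta''\geq1$. Put $J(f)=\kappa\mathcal L(f)-\sum_i\int\beta(f_i)$ for $|f|\leq1$, and choose $\kappa$ with $\sup J\geq2$. Replacing $f_i$ by $f_i^*=\tanh(\kappa(D_i-s_i))$ increases $J$ by at least $\frac12\|f_i-f_i^*\|_2^2$. So any $f$ that nearly maximises $J$ will do.
\end{proof}

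The next statement is the heart of the paper. It is proved in \S\ref{s:comp}.

\begin{prop}\label{compress}
For all $\kappa\geq1$ and $\eta,\eps_0>0$ there is $\delta>0$, independent of $f$, with the following property. For almost every component $\omega$ with $\|\mathsf e\|_{L^2(\omega)}\leq\delta$, and for all sufficiently large $L$ (depending on $f$ and $\omega$), there is a measurable map $x\mapsto y_x$ from $X$ to a set of at most $\exp(L^\eta)$ fields $Q_L\to[-1,1]^k$ such that
$$\int|y_x(t)-f(T^tx)|\,d\omega(x)\leq\eps_0\qquad\text{for all }t\in Q_L.$$
\end{prop}

\subsection{From low complexity to Host--Kra factors}
In this subsection $\dist$ is the normalised $\ell^1$ distance, and $[L]=\{0,\dots,L-1\}$ with $L\geq4$ even.

\begin{lem}\label{tensor}
Let $H\geq1$ and $\eps_0>0$, and let $\mathcal C_1,\dots,\mathcal C_q\subset[-1,1]^{[L]}$ be non-empty sets of size at most $e^H$. There is a set $\mathcal C$ of arrays $[L]^q\to[-1,1]$ with $\log|\mathcal C|=O_{q,\eps_0}(H^q\log L)$ such that every array $Y\colon[L]^q\to[-1,1]$ satisfies
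$$\dist(Y,\mathcal C)\leq3^q\Big(\eps_0+\sum_{l=1}^qd_l(Y)\Big).$$
Here $d_l(Y)$ is the average distance to $\mathcal C_l$ of the lines of $Y$ in direction $l$.
\end{lem}

\begin{proof}
We use induction on $q$, the case $q=1$ being trivial. Sample $n=O(H/\eps_0^2)$ independent uniform values of the last coordinate, and let $\dist'$ be the distance computed on the sample. By Hoeffding's inequality, each line $y$ in direction $q$ satisfies $\E\max_{c\in\mathcal C_q}|\dist'(y,c)-\dist(y,c)|\leq\eps_0$.

Approximate the $n$ sampled slices of $Y$ by induction. This gives an approximation $\tilde y$ of each line $y$ on the sample. Replace $y$ by a $c\in\mathcal C_q$ that minimises $\dist'(\tilde y,c)$. Then
$$\dist(y,c)\leq\dist(y,\mathcal C_q)+2\max_{c'}|\dist'(y,c')-\dist(y,c')|+2\dist'(y,\tilde y).$$
Averaging over the lines and the sample shows that some sample gives the required bound. The new array is determined by the sample and the $n$ approximate slices, which gives the count.
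\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction} under \textup{(A)}]
Suppose that $\mathcal L\neq0$, and take $\kappa$ from Lemma \ref{variational}. Take $r$ from Lemma \ref{generic} with $\vartheta=1/2$, and put $q=2r$ and $\eta=1/(2q)$. Let $0<\eps_0<1/4$, and let $\delta$ be given by Proposition \ref{compress}. Choose $f$ with $\mathcal L(f)\geq1/\kappa$ and $\|\mathsf e\|_2^2\leq\eps_0\delta^2$. Fix $i$ and put $\varphi=f_i-\pi f_i$. We will show that
\begin{equation}\label{goal}
\|\varphi\|_2^2=O_q(\eps_0).
\end{equation}
Since $\mathcal L(f)\leq\sum_i\|f_i-\pi f_i\|_1$, this is a contradiction for small $\eps_0$.

Let $r_L(\omega)$ be the infimum of $\int\dist\big((f_i(T^{jv_*}x))_{j\in[L]},\mathcal C\big)\,d\omega$ over the sets $\mathcal C$ of size at most $\exp(L^\eta)$. By Proposition \ref{compress} and Markov's inequality, $r_L$ has mean at most $4\eps_0$ for large $L$.

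Let $\gamma^{(1)},\dots,\gamma^{(q)}$ be independent, half with law $\mu^{*m}$ and half with law $\mu^{*2m}$. Put $h_l=\gamma^{(l)}v_*$ and $h=\sum_lh_l$. Fix these matrices and $\omega$, and consider the array
$$Y(\mathbf n)=f_i(T^{n_1h_1+\dots+n_qh_q}x),\qquad\mathbf n\in[L]^q,\quad x\sim\omega.$$
By \eqref{transport}, its lines in direction $l$ have the law of $(T^{jv_*}f_i)_{j}$ under $\omega\gamma^{(l)}$. Apply Lemma \ref{tensor} with nearly optimal sets $\mathcal C_l$.

Now restrict to a diagonal segment $\{\mathbf n+j(1,\dots,1):j\in[L/2]\}$ with $\mathbf n\in[L/2]^q$. A random point of a random such segment has density at most $2^q$ in $[L]^q$. Choosing the best $\mathbf n$ and using translation invariance, we obtain a set $\mathcal C$, depending on $\omega$ and the matrices, with $\log|\mathcal C|=O_{q,\eps_0}(\sqrt L\log L)$ and
$$\int\dist\big((f_i(T^{jh}x))_{j\in[L/2]},\mathcal C\big)\,d\omega\leq6^q\Big(2\eps_0+\sum_lr_L(\omega\gamma^{(l)})\Big).$$
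By stationarity, the right side has mean $O_q(\eps_0)$ for every $m$. Since $\|\varphi\|_2^2=\int f_i\varphi$, we get
\begin{equation}\label{maxc}
\|\varphi\|_2^2\leq O_q(\eps_0)+\E\int\max_{c\in\mathcal C}\frac2L\sum_{j\in[L/2]}c_j\,T^{jh}\varphi\,d\omega,
\end{equation}
where the expectation is over $\omega$ and the matrices.

Let $b_\omega(h)=\sum_S|\int\prod_{j\in S}T^{jh}\varphi\,d\omega|$, summed over the non-empty $S\subset[L/2]$. As $e^{z-z^2}\leq1+z$ for $|z|\leq1/2$, each $c\in\mathcal C$ satisfies
$$\int\exp\Big(\eps_0\sum_jc_jT^{jh}\varphi\Big)\,d\omega\leq e^{2\eps_0^2L}\int\prod_j(1+\eps_0c_jT^{jh}\varphi)\,d\omega\leq e^{2\eps_0^2L}(1+b_\omega(h)).$$
By Jensen's inequality, the integral in \eqref{maxc} is at most
$$4\eps_0+\frac{2(\log|\mathcal C|+b_\omega(h))}{\eps_0L}.$$
The function $b_\omega$ is null by (H5) and (H6). So $\E\,b_\omega(h)\to0$ as $m\to\infty$, by Lemma \ref{generic}. Letting $m\to\infty$ and then $L\to\infty$ proves \eqref{goal}.
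\end{proof}

\subsection{Systems without linear symmetry}

\begin{thm}\label{charfactor}
Assume \textup{(A)}. Let $(X,\nu)$ be any measure preserving $\Z^d$-system, let $v_1,\dots,v_k\in\Z^d$ be distinct, and let $f_1,\dots,f_k\in L^\infty(\nu)$ with $\pi f_1=0$. Then
$$\sum_\gamma\rho_N(\gamma)\int\prod_iT^{\gamma v_i}f_i\,d\nu\longrightarrow0.$$
\end{thm}

\begin{proof}
Suppose not, with $|f|\leq1$. Along a subsequence, the law of the field $(f(T^{\gamma t}x))_t$, with $\gamma\sim\rho_N$, converges to a stationary system in which the correlation at $v_1,\dots,v_k$ is non-zero. By Theorem \ref{reduction} and (H1), the first coordinate at the origin has a non-zero seminorm along $(\Z v_*,\dots,\Z v_*)$, of some length $n$. Let $3\eps$ be its $2^n$-th power.

Let $u_H(h)$ be the quantity \eqref{box} for $f_1$, with every $F_j$ equal to $\{0,h,\dots,(2^H-1)h\}$. By (H1) it lies in $[0,1]$ and is non-increasing in $H$. Moreover, if $H=H(N)\to\infty$ slowly enough, the $\rho_N$-average of $u_H(\gamma v_*)$ is at least $2\eps$. So $\int u_H\,d\sigma_m\geq\eps$ for at least $\eps N$ times $m\leq N$.

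Put $p=\lceil2/\eps^2\rceil$ and $\vartheta=\eps/(3p)$. Choose $p$ such times, all at least $\vartheta N$ and at mutual distance at least $\vartheta N$. Take $r$ from Lemma \ref{generic}, and put $p'=pr+1$. For each chosen time $m$ take $p'$ vectors with law $\sigma_m$, all independent, and call them $h_1,\dots,h_{pp'}$.

A limit point of the laws of the fields $\big(f_1(T^{\sum_ln_lh_l}x)\big)_{\mathbf n\in\Z^{pp'}}$ is a $\Z^{pp'}$-system. Its coordinate $y$ at the origin satisfies $\|y\|^{2^n}_{(\Z a,\dots,\Z a)}\geq\eps$ for each standard generator $a$. Lemma \ref{bessel} gives a set $I$ of at least $\eps^2pp'>p'+pr$ generators. So $I$ contains $r$ generators from each of two different times. After passing to a subsequence, Lemma \ref{generic} applies to these two times. If $a$ is the sum of these $2r$ generators, then by (H1) some seminorm of $y$ along $(\Z a,\dots,\Z a)$ is positive.

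However, (H6) and Lemma \ref{generic} give $\int\prod_{j\in S}T^{ja}y=0$ for every finite non-empty $S\subset\Z$. Most cubes in \eqref{box} have distinct vertices, so all these seminorms vanish. This is a contradiction.
\end{proof}

\section{Compressing approximate solutions}\label{s:comp}

We now prove Proposition \ref{compress}, in the notation of \S\ref{s:fix}. It is enough to obtain the bound $\exp(L^{C\eta})$ for small $\eta$, with $C$ depending only on $d$. Put $V=\{v_j-v_i:i\neq j\}$. For a finitely supported measure $\rho$ of mass at most $1$, let
$$\mathsf d_\rho(x)=\max_i\Big|\sum_\gamma\rho(\gamma)\Phi_i(x\gamma)-D_i(x)\Big|.$$
By \eqref{transport},
\begin{equation}\label{rule}
\Big|f_i-\tanh\Big(\kappa\sum_\gamma\rho(\gamma)\,w(x\gamma)\prod_{j\neq i}T^{\gamma(v_j-v_i)}f_j-\kappa s_i\Big)\Big|\leq\mathsf e+\kappa\,\mathsf d_\rho.
\end{equation}
On a component, $\theta$ and the weights $w(x\gamma)$ are constant.

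By \eqref{hopf}, for almost every $\omega$ we have $\|\mathsf d_\rho\|_{L^2(\omega)}\to0$ when $\rho=\rho_N$. The same holds when $\rho$ is the average of $\mu^{*n}$ over $\alpha N\leq n\leq\alpha'N$, for fixed $\alpha<\alpha'$. It also survives the removal of a set of $\rho$-mass $o(1)$.

\subsection{One-sided formulas}
Let $C_1=k(4\kappa k)^k$. A \emph{formula} is a function $\Psi$, with values in $[-1,1]^k$, of finitely many values $T^uf$ ($u\in I$) and $T^us$ ($u\in I'$), whose Lipschitz constants in the separate arguments add up to at most $C_1$. Its \emph{inputs} are the points of $I$, and its \emph{size} is $|I|+|I'|$. It is \emph{valid} in $\omega$ if $\|f-\Psi\|_{L^2(\omega)}\leq C_1\delta$.

\begin{lem}\label{onesided}
Almost every component with $\|\mathsf e\|_{L^2(\omega)}\leq\delta$ has a valid formula with inputs in $\{\langle\theta,u\rangle\geq1\}$, and one with inputs in $\{\langle\theta,u\rangle\leq-1\}$.
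\end{lem}

\begin{proof}
We show by induction on $i$ that, for every $H>0$, there is a scalar formula for $f_i$ with inputs in $\{\langle\theta,u\rangle\geq H\}$, total Lipschitz constant at most $(4\kappa k)^i$, and error at most $(4\kappa k)^i\delta$.

Use \eqref{rule}, where $\rho$ is the restriction of $\rho_N$ to those $\gamma$ with $|\langle\theta,\gamma u\rangle|\geq H$ for all $u\in V$. By (R2), $\kappa\|\mathsf d_\rho\|_2\leq\delta$ for large $N$. If $w(x\gamma)=1$ and $j>i$, then $\langle\theta,\gamma(v_j-v_i)\rangle\geq H$, as required. The factors with $j<i$ are evaluated at finitely many points, all of height at least $-H'$ for some $H'$. Replace them by the formulas for $f_j$ with parameter $H+H'$. The stated bounds follow, since $2+\kappa+\kappa k(4\kappa k)^{i-1}\leq(4\kappa k)^i$.

For the other half-space, run the induction downwards from $i=k$.
\end{proof}

Let $1/c$ be a positive integer. We call $n$ \emph{$c$-good} for $\omega$ if, for every $z\in\Z^d$ with $|z|\geq2^n$, there is a valid formula of size at most $1/c$ whose inputs satisfy $|z-u|\leq|z|-c2^n$. Otherwise $n$ is \emph{$c$-bad}.

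\begin{lem}\label{goodscales}
For almost every component with $\|\mathsf e\|_{L^2(\omega)}\leq\delta$, there is $c$ such that the $c$-bad integers have upper density less than $\eta$.
\end{lem}

\begin{proof}
Let $\Omega_p$ be the set of components for which the two formulas of Lemma \ref{onesided} exist with size at most $p$ and inputs in $B(p)$. Only countably many formulas arise in that proof, so these sets can be taken measurable. The sequence $\omega\gamma_m$ is stationary, and $\|\mathsf e\|_2$ is constant along it. By Birkhoff's theorem, the density of the $m$ with $\omega\gamma_m\in\Omega_p$ almost surely tends to $1$ as $p\to\infty$.

Fix $\omega$ and $d$ independent typical paths. By (R3) their limit vectors $\xi$ form a basis, and none is orthogonal to $\theta$. So there is $c_0>0$ such that every unit vector $z_0$ satisfies $|\langle z_0,\xi\rangle|\geq c_0$ for one of the paths. Along each path, $\theta\gamma_m=\pm\zeta_m+o(1)$, and for $u\in B(p)$ we have
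$$\gamma_mu=\|\gamma_m\|\big(\langle\zeta_m,u\rangle\xi+o(1)\big).$$
By \eqref{transport}, a formula that is valid in $\omega\gamma_m$ becomes valid in $\omega$ when each position $u$ is replaced by $\gamma_mu$. Suppose that $m$ is large, $\omega\gamma_m\in\Omega_p$ and $|\langle z_0,\xi\rangle|\geq c_0$. Then one of the two formulas gives a valid formula in $\omega$ whose inputs satisfy
$$|u|\leq p\|\gamma_m\|,\qquad\langle z_0,u\rangle\geq c_0\|\gamma_m\|/2.$$
Take $z_0=z/|z|$. If $|z|\geq2p^2\|\gamma_m\|/c_0$, expanding the square gives $|z-u|\leq|z|-c_0\|\gamma_m\|/4$.

For each path, let $m(n)$ be the last time before $\|\gamma_m\|$ first exceeds $c_02^n/(2p^2)$. As $\mu$ is finitely supported, $\|\gamma_{m(n)}\|$ is comparable to this threshold, and $n\mapsto m(n)$ has fibres of bounded size, with constants depending only on $\mu$. By (R1), $m(n)\sim n\log2/\lambda_1$. So for large $p$, outside a set of $n$ of upper density less than $\eta$, we have $\omega\gamma_{m(n)}\in\Omega_p$ for all $d$ paths. The large $n$ with this property are $c$-good, for a suitable $c$ depending on $p$, $c_0$ and $\mu$.
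\end{proof}

\subsection{Predictors}
We first fix the constants. Put $\beta=\eta/(12d)$ and $\lambda=(1-\beta)\lambda_1$. Choose $r$ so large that \eqref{flat} holds for all $u\in V$, and that the $r$-th powers of the bounds \eqref{ratl} are summable over all rational points. Below, $C_2$ and $C_3$ depend only on $\mu$, $V$, $k$, $\kappa$ and $r$. We take $0<\eps\leq\eps_0/3$ small in terms of these data, and $\delta=\eps^2$. All these choices are independent of $f$.

Fix a typical component $\omega$ with $\|\mathsf e\|_{L^2(\omega)}\leq\delta$. From now on, norms and probabilities on $X$ refer to $\omega$. Define the positive operator
$$\mathsf S_\rho=\kappa\sum_{u\in V}\sum_\gamma\rho(\gamma)T^{\gamma u},$$
which has norm at most $\kappa k^2$ on each $L^p$. It is a Fourier multiplier. For $\rho=\rho_N$ the multipliers converge pointwise: to zero at irrational points, and at rational points by the theory of finite Markov chains. So $\mathsf S_{\rho_N}$ converges strongly in $L^2$ to a positive operator $\Pi$. By ergodicity, the projection of a function $U$ to an eigenspace of $T$ is bounded by $\|U\|_1$. Thus \eqref{ratl} gives
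\begin{equation}\label{hyper}
\|\Pi^rU\|_\infty\leq C_3\|U\|_1.
\end{equation}

By (H7) there is a Lipschitz function $s'$ on a nilsystem factor, with $|s'|\leq1$ and $\|s-s'\|_2\leq\delta/\kappa$. On any cube of side $R$, the field $t\mapsto s'(T^tx)$ is uniformly within $\delta/\kappa$ of one of $R^{O(1)}$ fields, which we call \emph{side fields}. Put
$$\mathsf e'=\mathsf e+\kappa|s-s'|+\delta,\qquad U_0=\eps+\sum_{i<r}\Pi^i(\mathsf e'+\delta).$$
Then $\|\mathsf e'\|_2\leq3\delta$, and $\|U_0\|_2\leq2\eps$ if $\eps$ is small.

Fields take values in $[-1,1]^k$. A field $y$ is a \emph{$U$-approximation of $x$} on a set $W$ if $|y(t)-f(T^tx)|\leq U(T^tx)$ for all $t\in W$.

\begin{defn}
A \emph{predictor at scale $R$} consists of a finite set $E\subset\Z^d$, a measurable function $U\geq0$, and a finite list of fields on $Q_R$ for each field $y$ on $Q_R+E$. We require, for almost every $x$ and every $y$, that if $y$ is a $U_0$-approximation of $x$ on $Q_R+E$, then its list contains a $U$-approximation of $x$ on $Q_R$. We call $E$ the \emph{support} and $U$ the \emph{error}. The \emph{cost} is the logarithm of the maximal length of a list. The predictor is \emph{accurate} if $\|U\|_2\leq3\eps$.
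\end{defn}

We may always truncate $U$ at $2$, and a predictor can be used on any translate of $Q_R$. The \emph{trivial} predictor returns its input. It has support $\{0\}$ and is accurate.

Predictors can be fed into a valid formula $\Psi$. For each input $u$, use an accurate predictor with support $E_u$ on $u+Q_R$, and try all side fields for the arguments $T^us$. The result has support $\bigcup_u(u+E_u)$, and its error satisfies
\begin{equation}\label{feed}
\|U\|_2\leq3C_1\eps+C_1\delta\leq4C_1\eps.
\end{equation}
Its cost is at most the sum of the costs, plus $O(\log R)$ for each side argument. The next two lemmas undo the loss of accuracy in \eqref{feed}.

For a side field $\varsigma$, let $\mathcal R_\rho$ be the map on fields given by
$$(\mathcal R_\rho y)_i(t)=\tanh\Big(\kappa\sum_\gamma\rho(\gamma)\,w(x\gamma)\prod_{j\neq i}y_j\big(t+\gamma(v_j-v_i)\big)-\kappa\varsigma_i(t)\Big).$$
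It depends on $x$ only through $\omega$. Letting $\mathsf S_\rho$ act on functions on $\Z^d$ by translations, we have $|\mathcal R_\rho y-\mathcal R_\rho y'|\leq\mathsf S_\rho|y-y'|$. So by \eqref{rule}, with the right side field,
\begin{equation}\label{apply}
\mathcal R_\rho\text{ takes $U$-approximations to }(\mathsf S_\rho U+\mathsf e'+\kappa\,\mathsf d_\rho)\text{-approximations.}
\end{equation}

\begin{lem}[Linearisation]\label{newton}
There is $R_0=R_0(\omega)$ with the following property. Given a predictor at scale $R\geq R_0$ with support $E$, error $U$ and cost $h$, there is one with support $E+B(dR)$, cost at most $3^dh+R^\eta$, and error $U'$ satisfying
$$\|U'\|_1\leq C_2(\|U\|_2^2+\delta).$$
\end{lem}

\begin{proof}
Let $\rho$ be the average of $\mu^{*n}$ over $(1-2\beta)\log R\leq\lambda_1n\leq(1-\beta)\log R$, restricted to $\|\gamma\|\leq R^{1-\beta/2}$. By (R1), $\kappa\|\mathsf d_\rho\|_2\leq\delta$ for large $R$. The kernel of $\mathsf S_\rho^r$ is supported in $B(R)$. By \eqref{flat} and H\"older's inequality, it is bounded pointwise by $O(R^{-d+\eta/4})$.

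Use the given predictor on $Q_R$ and its neighbouring cubes to obtain a $U$-approximation $\tilde y$ on $Q_R+B(R)$. Let $y(t)=f(T^tx)$ be the true field, and put $\varphi=y-\tilde y$. By \eqref{apply}, $\mathcal R_\rho^ry$ is an approximation with error $\sum_{i<r}\mathsf S_\rho^i(\mathsf e'+\kappa\,\mathsf d_\rho)$.

The second-order Taylor remainder of $\mathcal R_\rho$ at an increment $\varphi$ is $O(\mathsf S_\rho|\varphi|^2)$. By Cauchy--Schwarz, $(\mathsf S_\rho|\varphi|)^2\leq\kappa k^2\,\mathsf S_\rho|\varphi|^2$. Induction on the number of iterations therefore gives
\begin{equation}\label{taylor}
\big|\mathcal R_\rho^ry-\mathcal R_\rho^r\tilde y-\mathsf J\varphi\big|\leq C\,\mathsf S_\rho^r|\varphi|^2,
\end{equation}
where $\mathsf J$ is the derivative of $\mathcal R_\rho^r$ at $\tilde y$, and $C=C(\kappa,k,r)$. The operator $\mathsf J$ is determined by $\tilde y$ and $\varsigma$, and its kernel is dominated by that of $\mathsf S_\rho^r$.

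It remains to put the unknown term $\mathsf J\varphi$ in a short list. Round $\varphi$ to multiples of $\delta$, which changes $\mathsf J\varphi$ by at most $C\delta$. Let $\mathcal T$ contain each site independently with probability $p=R^{-d+\eta/2}$, and put $\varphi'=p^{-1}\mathbf 1_{\mathcal T}\varphi$. Each coordinate of $\mathsf J\varphi'(t)$ is a sum of independent terms of size $O(R^{-\eta/4})$, with total variance $O(R^{-\eta/4})$. By Bernstein's inequality, for large $R$ there is a choice of $\mathcal T$ with $|\mathcal T|=O(R^{\eta/2})$ and $|\mathsf J\varphi'-\mathsf J\varphi|\leq\delta$ throughout $Q_R$.

There are $\exp(O(R^{\eta/2}\log R))$ possible pairs $(\varsigma,\varphi')$. List all the fields $\mathcal R_\rho^r\tilde y+\mathsf J\varphi'$, truncated to $[-1,1]^k$. One of them has error at most
$$U'=C\,\mathsf S_\rho^r(U^2)+\sum_{i<r}\mathsf S_\rho^i(\mathsf e'+\kappa\,\mathsf d_\rho)+(C+1)\delta,$$
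which satisfies the stated bound.
\end{proof}

We now require $C_2(16C_1^2+1)\eps^2\leq\eps/C_3$.

\begin{lem}[Correction]\label{correct}
There are $c_1>0$ and $K_0$ with the following property. Let $K\geq K_0$, and consider finitely many predictors, at scales at least $R_0$, with errors of $L^2$ norm at most $4C_1\eps$. There is a random set $\Sigma\subset\Z^d$, with $0\in\Sigma$ and $|\Sigma|\leq k^2K$, such that the following holds for each of these predictors with probability at least $1-e^{-c_1K}$. If it has scale $R$, support $E$ and cost $h$, then it can be replaced by one with support $E+B(dR)+r\Sigma$, cost $O(K^r(h+R^\eta))$, and error $U'$ such that
$$\omega(U'>U_0)\leq e^{-c_1K}.$$
In that case the new predictor is accurate.
\end{lem}

\begin{proof}
First apply Lemma \ref{newton}. This gives an error $U\leq2$ with $\|U\|_1\leq\eps/C_3$. Put $V_0=U$ and $V_{i+1}=\Pi V_i+\mathsf e'+\delta$. These functions are bounded in terms of $\kappa,k,r$ for $i\leq r$, and $V_r\leq U_0$ by \eqref{hyper}.

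Let $\rho$ be the empirical measure of $K$ independent samples from $\rho_N$. Let $\Sigma$ consist of $0$ and the vectors $\gamma u$, with $\gamma$ a sample and $u\in V$. Put
$$\mathcal B=\{x:\ \mathsf S_\rho V_i+\kappa\,\mathsf d_\rho>\Pi V_i+\delta\text{ at $x$ for some }i<r\}.$$
As $N\to\infty$, we have $\mathsf S_{\rho_N}V_i\to\Pi V_i$ and $\mathsf d_{\rho_N}\to0$ in $L^2$. Hoeffding's inequality at each $x$ gives $\E\,\omega(\mathcal B)\leq Ce^{-c'K}+o_{N\to\infty}(1)$, where $C$ and $c'>0$ depend only on $\kappa,k,r,\delta$. Take $N$ so large that the last term is at most $e^{-c'K}$ for each of the finitely many predictors.

Now apply $\mathcal R_\rho$ a total of $r$ times, using the predictor on the cubes $u+Q_R$ with $u\in r\Sigma$. By \eqref{apply} and induction, the resulting error is at most $V_r$ at $x$, unless $T^ux\in\mathcal B$ for some $u\in r\Sigma$. Hence $\omega(U'>U_0)\leq(k^2K)^r\omega(\mathcal B)$, and Markov's inequality gives the claim. Finally, $\|U'\|_2\leq2\eps+2e^{-c_1K/2}\leq3\eps$ if $K_0$ is large.
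\end{proof}

\subsection{Extrapolation}
Each correction enlarges the support by a set $\Sigma$ of remote translates. We keep the total size under control by using the same sets $\Sigma$ at all scales, since iterated sums of a fixed set grow only polynomially.

\begin{proof}[Proof of Proposition \ref{compress}]
Take $c$ from Lemma \ref{goodscales}. Let $A=2^a$ and $L=A^b$, where $a$ is large and $b\to\infty$. Fix $j_0$ with $A^{j_0}\geq R_0$, and consider the indices $j_0\leq j<b$. Let $b_j$ be the number of $c$-bad integers in $[aj,a(j+1))$. For large $b$ we have $\sum_jb_j\leq\eta ab$. In this proof $C$ denotes constants depending only on $d$.

\emph{Step 1 (from scale $A^j$ to scale $A^{j+1}$).} We claim that there are a set $\Sigma\ni0$, of size bounded independently of $b$, and finite sets $\Theta_j$, with the following properties. For each $j$, with $R=A^j$, and for each $t\in Q_{AR}\cap R\Z^d$, there is an accurate predictor at scale $R$ whose support $E$ satisfies
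\begin{equation}\label{stepone}
t+Q_R+E\subset Q_R+\Theta_j+\Sigma.
\end{equation}
Its cost is $O(R^\eta)$, uniformly in $j$ and $b$. Moreover $|\Theta_j|\leq(Ca/c)^dC^{b_j}$, except for at most $\eta b$ indices $j$, for which $|\Theta_j|\leq A^d$.

Say that a radius $\varrho$ is \emph{reached with} a set $W$ if, for every $z\in B(\varrho)$, there is an accurate predictor at scale $R$ with support in $z+W$. The trivial predictor reaches $R$ with $B(R)$. We double the radius $a$ times. Suppose that $2^n$ has been reached with $W$.

If $n$ is $c$-bad, cover $B(2^{n+1})$ by at most $C$ translates of $B(2^n)$. Then $2^{n+1}$ is reached with a union of $C$ translates of $W$.

If $n$ is $c$-good, we advance in $1/c$ steps of length $c2^n$. Suppose that $\varrho\geq2^n$ is reached with $W$, and let $z\in R\Z^d$ satisfy $\varrho<|z|\leq\varrho+c2^n$. Take the formula provided for $z$. Each input $u$ has $|z-u|\leq\varrho$, so there is an accurate predictor with support in $z-u+W$. Feeding these into the formula gives a predictor with support in $z+W$ that satisfies \eqref{feed}. Correct it by Lemma \ref{correct}. An arbitrary point of $B(\varrho+c2^n)$ can be rounded towards the origin to a point of $R\Z^d$. So $\varrho+c2^n$ is reached with $W+B(2dR)+r\Sigma_\ell$, where $\Sigma_\ell$ is the set used for the correction at this step.

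There are at most $a/c$ such steps. We perform the $\ell$-th step simultaneously for all $j$, with a single set $\Sigma_\ell$. At each step at most $(3A)^d$ predictors are corrected for each $j$. By averaging, we can choose $\Sigma_\ell$ so that a correction fails for at most $(3A)^de^{-c_1K}b$ indices $j$. Choose $K=K(a,c)$ so large that at most $\eta b$ indices fail in total. For those indices, use trivial predictors and $\Theta_j=Q_{AR}\cap R\Z^d$.

Put $\Sigma=\sum_\ell r\Sigma_\ell$. For the other indices, one more covering takes us from the radius $AR$ to $dAR$. This radius is reached with a union of $C^{b_j+1}$ translates of $B(CaR/c)+\Sigma$. Take $z=-t$, and cover $Q_R+B(CaR/c)$ by translates of $Q_R$, to obtain \eqref{stepone}. The number of operations and the factors by which they multiply costs are independent of $j$ and $b$. This proves the claim.

\emph{Step 2 (making failures rare).} Apply Lemma \ref{correct} to all these predictors at once, with
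$$K'=\lceil(d+2)/c_1\rceil\,ab,\qquad\text{so that}\qquad e^{-c_1K'}\leq L^{-d-2}.$$
There are at most $bA^d$ predictors, so a single set $\Sigma'$ succeeds for all of them. The new errors satisfy $\omega(U'>U_0)\leq L^{-d-2}$, and the new costs are $O(K'^rL^\eta)$. After enlarging each $\Theta_j$ by a factor $C$, the inclusion \eqref{stepone} holds with $\Sigma+r\Sigma'$ in place of $\Sigma$.

\emph{Step 3 (counting).} Define
$$\Xi_b=\{0\},\qquad\Xi_j=\Xi_{j+1}+\Theta_j+\Sigma+r\Sigma',\qquad W_j=Q_{A^j}+\Xi_j.$$
Then $|\Xi_j|\leq|b\Sigma|\cdot|rb\Sigma'|\cdot\prod_{j'}|\Theta_{j'}|$. By commutativity,
$$|b\Sigma|\leq(b+1)^{|\Sigma|},\qquad|rb\Sigma'|\leq\binom{rb+k^2K'}{rb}\leq(C'a)^{rb},$$
with $C'$ independent of $a$ and $b$. Also $\prod_{j'}|\Theta_{j'}|\leq(Ca/c)^{db}\,2^{C\eta ab}$. Choose $a$ so large that $(C'a)^r(Ca/c)^d\leq2^{\eta a}$. For large $b$ we obtain
$$|\Xi_j|\leq L^{C\eta}\qquad\text{for all }j.$$

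Rounding $f$ to multiples of $\eps$ gives a $U_0$-approximation on $W_{j_0}$, from a list of length $\exp(O(L^{C\eta}))$. The set $W_{j+1}$ is a union of at most $A^dL^{C\eta}$ cubes of side $A^j$. By \eqref{stepone}, each of them is predicted from $W_j$. Apply the predictors successively, keeping all choices from all lists. This produces at most $\exp(L^{(C+2)\eta})$ fields on $W_b=Q_L$, for large $b$.

One of these fields is a $U_0$-approximation of $x$, provided that $U'(T^tx)\leq U_0(T^tx)$ at every site $t$ where a predictor with error $U'$ is used. If $C\eta\leq1$, this fails with probability at most $b\,L^{d+1}L^{-d-2}=o(1)$. So at each site the mean error is at most $\|U_0\|_1+o(1)\leq3\eps\leq\eps_0$. For an arbitrary large side length, restrict from the next power of $A$.
\end{proof}

\section{From nilsystems to polynomials}\label{s:poly}

\subsection{Stationary random polynomials}

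\begin{lem}\label{nilstiff}
Assume \textup{(A)} or \textup{(B)}. Every $\mu$-stationary measure $m$ on $\Poly_s(M)$ is a mixture of $\Gamma$-invariant algebraic measures.
\end{lem}

\begin{proof}
Under (A) this follows from Theorem \ref{BQthm}, since $m=m*\rho_N$.

Assume (B). The value $P(0)$ is $\Gamma$-invariant, so we may condition on it. Then $m$ lives on a nilmanifold of the group of polynomial maps $\Z^d\to G$ that send $0$ to the identity. The group $\Gamma$ acts on this nilmanifold by automorphisms. The Lie algebra is a sum of symmetric powers of positive degree, so it has no non-zero $\SL_d$-invariant vector.

\emph{Step 1 (reduction to generic points).} Call a connected subnilmanifold \emph{rational} if it contains a rational point. There are countably many of these, and the components of an intersection of two are again rational. So each $P$ lies in a smallest one, $Y(P)$. The law of $Y(P)$ is a stationary measure on a countable set. By the maximum principle, it is invariant and carried by finite orbits.

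Fix $Y$ of positive mass, and let $m'$ be $m$ conditioned on $Y(P)=Y$. It suffices to show that $m'$ is the Haar measure of $Y$. A finite-index subgroup $\Gamma'$ fixes $Y$ and a rational point in it, and so acts on $Y$ by automorphisms. By optional stopping, $m'$ is stationary for the law of the first return of $g_n\cdots g_1$ to $\Gamma'$. This law again satisfies (B), so we may assume that $\Gamma'=\Gamma$.

\emph{Step 2 (a polynomial curve).} There are transvections $u_1,\dots,u_p\in\Gamma$ such that the products $u_1^{l_1}\cdots u_p^{l_p}$ are Zariski dense in $\SL_d$. Substitute $l_i=l^{K^i}$, with $K$ large. This gives a polynomial map $g\colon\Z\to\Gamma$, with $g(0)=1$, whose image in the action on the abelianised Lie algebra of $Y$ has the same affine span as $\SL_d$. That representation is semisimple and has no invariant vector, so the differences of elements of $\SL_d$ span a space containing the identity. Hence there are integers $q\neq0$ and $c_j$, $l_j$, with $\sum_jc_j=0$, such that
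\begin{equation}\label{linrel}
\sum_jc_j\,g(l_j)=q\cdot\mathrm{id}
\end{equation}
on the abelianisation torus of $Y$.

\emph{Step 3 (equidistribution).} For $P\sim m'$, the sequence $l\mapsto P\circ g(l)\circ\gamma_n$ is a random polynomial sequence in $Y$, of degree bounded independently of $n$. Such sequences form a compact space. Let $Q$ be a limit in law along a subsequence. By Lemma \ref{mart}, each $Q(l)$ has law $m'$.

If $m'$ is not Haar, then with positive probability $Q$ is not equidistributed. By Leibman's criterion, there is a non-trivial character $\chi$ of the abelianisation, written additively, that is constant along $Q$ with positive probability. The relation \eqref{linrel} passes to the limit and gives $q\chi(Q(0))=\sum_jc_j\chi(Q(l_j))=0$ on this event. So $m'$ charges a proper rational subnilmanifold of $Y$, which contradicts its definition.
\end{proof}

\begin{lem}\label{algebraic}
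Assume \textup{(A)} or \textup{(B)}. Every ergodic $\Gamma\ltimes\Z^d$-invariant measure $m$ on $\Poly_s(M)$ is algebraic.
\end{lem}

\begin{proof}
Let $m'$ be a $\Gamma$-invariant algebraic measure. The Haar measure of a connected subnilmanifold is the limiting distribution of a linear orbit $(z^ny)_n$, and $(t,n)\mapsto T^t(z^ny)$ is polynomial. By Leibman's theorem, the averages of $T^tm'$ along any F\o lner sequence converge to a finite convex combination $\bar m'$ of Haar measures of connected subnilmanifolds. The limit does not depend on the F\o lner sequence, so it is $\Gamma\ltimes\Z^d$-invariant.

By Lemma \ref{nilstiff}, $m$ is a mixture of such measures $\bar m'$. By ergodicity it equals one of them. Haar measures of distinct connected subnilmanifolds are mutually singular. So the group permutes those that occur in $m$, transitively by ergodicity, and their weights are equal.
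\end{proof}

\subsection{Proofs of the main results}
Let $X=\{0,1\}^{\Z^d}$ and $f(x)=x(0)$. For an ergodic translation-invariant measure $\omega$ on $X$, let $\omega'$ be the law of the set obtained by drawing $x\sim\omega$ and retaining each $t$ independently with probability $\pi f(T^tx)$.

By (H7) we can write $\pi f=\phi\circ p$, where $p=(p_i)_i\colon X\to\prod_iM_i$ lists nilsystem factors. Let $m_\omega$ be the law of the orbit $P(t)=p(T^tx)$. It is a translation-invariant measure on $\prod_i\Poly_1(M_i)$. For a measure $m$ on this space, let $\mathcal S(m)$ be the law of the set sampled with probabilities $\phi(P(t))$. Then
$$\omega'*\rho_N=\mathcal S(m_\omega*\rho_N).$$
Under each $m_\omega*\rho_N$, and under each limit point of these measures, every $P(t)$ has law $p_*\omega$. Approximating $\phi$ in $L^1(p_*\omega)$ by continuous functions shows that $\mathcal S$ is continuous on the measures with this property.

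\begin{proof}[Proof of Theorem \ref{main}]
Let $\nu$ be the law of $\Lambda$. By Theorem \ref{reduction}, $\nu$ is the average of $\omega'$ over its components $\omega$. So the $\nu$-almost everywhere convergence in \eqref{hopf} holds $\omega'$-almost everywhere for almost every $\omega$. Hence $\omega'*\rho_N$ converges to some $\bar\omega$, and $\nu$ is the average of the $\bar\omega$.

Let $m$ be a limit point of $m_\omega*\rho_N$. It is stationary and translation-invariant. By Lemma \ref{nilstiff}, applied to each finite product, it is $\Gamma\ltimes\Z^d$-invariant. So $\bar\omega=\mathcal S(m)$ is invariant, and (1) follows.

If $\nu$ is ergodic, then $\nu=\bar\omega=\mathcal S(m)$ for almost every $\omega$. For the same reason we may replace $m$ by a typical ergodic component under $\Gamma\ltimes\Z^d$. By Lemma \ref{algebraic}, the law of each $(P_1,\dots,P_n)$ is then algebraic. So $\Lambda$ is a polynomial process.

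Finally, choose $\phi'$ with values in $[0,1]$, depending on finitely many coordinates, such that $\E|\phi-\phi'|(P(0))\leq\eps$. Sample $\Lambda$ and $\Lambda'$ with the same $P$ and the same uniform variables at each site. This is the required coupling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{equi}]
By (H5) and dominated convergence, we may assume that the law $\omega$ of $\Lambda$ is ergodic under translations. By Theorem \ref{charfactor}, $\omega*\rho_N-\omega'*\rho_N\to0$. By Theorem \ref{BQthm}, applied to each finite product, $m_\omega*\rho_N$ converges. Hence so does $\omega'*\rho_N$. The limit is stationary and translation-invariant, so it is a mixture of polynomial processes by Theorem \ref{main}. If $\omega$ is weakly mixing, then $\pi f$ is constant and $\omega'$ is Bernoulli.
\end{proof}

\begin{proof}[Proof of Proposition \ref{heis}]
Let $M$ be the Heisenberg nilmanifold, and let $z$ be the element of order two in its central circle. Choose a Borel function $\chi\colon M\to\{\pm1\}$ with $\chi(zy)=-\chi(y)$. Let $P$ be Haar-random in $\Poly_1(M)$, and put $\Lambda=\{t:\chi(P(t))=1\}$.

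Let $\Lambda'$ be sampled with probabilities $\phi(Q(t))$, where $Q$ is a translation-invariant random polynomial with values in $\T^m$. Any translation-invariant coupling of $\Lambda$ and $\Lambda'$ extends to one that includes $P$ and $Q$.

The function $\mathbf 1_{0\in\Lambda'}-\phi(Q(0))$ has vanishing correlations at distinct sites, so it is orthogonal to $Z^\infty$. By (H7), $\chi(P(0))$ is measurable with respect to $Z^\infty$. Thus
$$\E\big[\chi(P(0))\mathbf 1_{0\in\Lambda'}\big]=\E\big[\chi(P(0))\phi(Q(0))\big].$$
We claim that this is zero. By approximation in $L^2$, we may replace $\phi$ by a character, and $\chi$ by a continuous complex function $F$ that transforms by a non-trivial character of the central circle. Then
$$F(P(nv_*))\,\phi(Q(nv_*))=F(z_nP(nv_*))$$
for a polynomial sequence $z_n$ in the centre. Almost surely, the projection of $P(nv_*)$ to the abelianisation is equidistributed. By Leibman's criterion, $z_nP(nv_*)$ is then equidistributed in $M$, so the average over $n$ tends to $\int F=0$. The claim follows from translation invariance. Therefore
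$$\Prob(0\in\Lambda\triangle\Lambda')=\E\Big[\frac{1+\chi(P(0))}2-\chi(P(0))\mathbf 1_{0\in\Lambda'}\Big]=\frac12.\qedhere$$
\end{proof}

\end{document}
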